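\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{defi}{Definition}[section]
\newtheorem{theo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemm}[defi]{Lemma}
\newtheorem{coro}[defi]{Corollary}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{rema}[defi]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ini}{in}

\title[Slopes of holonomic $\D$-modules]{Boundedness and comparison of the slopes of a holonomic $\D$-module}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

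\begin{abstract}
\noindent
A holonomic $\D$-module has locally finitely many slopes along a given hypersurface. J.-B.~Teyssier conjectured that these slopes remain bounded when the hypersurface varies. We prove this conjecture with an explicit bound, linear in the multiplicity of the characteristic cycle, and we extend it to submanifolds of any codimension. We also solve his problem of comparing these slopes with those defined by nearby cycles: the slopes along a divisor are exactly the positive nearby slopes of its local equations. Finally, we give an analytic interpretation of the algebraic slopes in any codimension.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
Let $X$ be a complex manifold of dimension $n$ and let $\M$ be a holonomic $\D_X$-module. If $n=1$, the irregularity of $\M$ at a point is measured by the slopes of a Newton polygon. We normalize them so that $e^{1/t^r}$ has slope $r$. There are three generalizations to several variables.

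Y.~Laurent \cite{La} defines the \emph{algebraic slopes} of $\M$ along a submanifold by means of microcharacteristic varieties. Z.~Mebkhout \cite{Me} defines the \emph{analytic slopes} along a hypersurface by means of the Gevrey filtration of the irregularity complex: a jump at the Gevrey order $s$ corresponds to the slope $1/(s-1)$. Along a hypersurface, these two notions agree \cite{LM}. Finally, starting from a construction of P.~Deligne \cite{De}, J.-B.~Teyssier \cite{Te} attaches \emph{nearby slopes} to $\M$ and to a function $f$. They are the slopes of the connections $\N$ in one variable for which the nearby cycles $\psi_f(\M\otimes f^+\N)$ do not vanish.

Conjecture 1 of \cite{Te} states that every point of $X$ has a neighbourhood in which the analytic slopes of $\M$ along \emph{all} germs of hypersurfaces are bounded by one constant. The main theorem of \cite{Te} is the corresponding statement for nearby slopes. Its proof uses the resolution of turning points of K.~Kedlaya \cite{Ke} and T.~Mochizuki \cite{Mo}, and the bound is read off such a resolution. The comparison between nearby slopes and analytic slopes is left there as a problem.

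\subsection{}
We settle the conjecture and the problem. For $a\in X$, let $\mu_a(\M)$ be the multiplicity of the characteristic cycle of $\M$ at the point $(a,0)$ of $T^*X$. This number is a locally bounded function of $a$. Hence the following theorem contains Teyssier's conjecture.

\begin{theorem}\label{T1}
Assume that $\mu_a(\M)\le\mu$ for all $a\in X$. Then:
\begin{enumerate}
\item the algebraic slopes of $\M$ along any germ of submanifold, of any codimension, are at most $2n\mu$;
\item the analytic slopes of $\M$ along any germ of effective divisor, possibly singular or non-reduced, are at most $(2n+2)\mu$.
\end{enumerate}
\end{theorem}

The order of growth in $\mu$ is optimal, since $\OO_\C[1/t]e^{1/t^r}$ has slope $r$ and multiplicity $r+2$ at $0$. We do not claim that the factor $2n$ is optimal.

\begin{theorem}\label{T2}
Let $Z$ be an effective divisor of $X$ and let $r>0$ be rational. Then $r$ is an analytic slope of $\M$ along $Z$ if and only if it is a nearby slope of $\M$ for some local equation of $Z$.
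\end{theorem}

In particular, all nearby slopes are at most $(2n+2)\mu$. This makes the main theorem of \cite{Te} explicit and proves it without any resolution.

The next theorem extends the comparison theorem of \cite{LM} to any codimension. Gevrey series along $Y$ itself are not suitable for this purpose (see remark \ref{example}).

\begin{theorem}\label{T3}
Let $Y\subset X$ be the zero fibre of a submersion $(f_1,\dots,f_p)$. The algebraic slopes of $\M$ along $Y$ are the analytic slopes of $\M\boxtimes\OO_{\mathbb P^{p-1}}$ along the smooth hypersurface $\{y_1f_1+\dots+y_pf_p=0\}$ of $X\times\mathbb P^{p-1}$.
\end{theorem}

\subsection{}
The definitions are recalled in section \ref{defs}. For a fixed submanifold $Y$ and for $r$ large, Laurent's variety of index $r$ lies in the normal cone of the characteristic variety along $T^*_YX$. To prove theorem \ref{T1}, we show that ``large'' can be made independent of $Y$ (see section \ref{bound}). A {\L}ojasiewicz inequality for the characteristic ideal does not involve $Y$. The Brian\c con--Skoda theorem turns it into a B\'ezout identity with a controlled exponent, as in W.~D.~Brownawell's effective Nullstellensatz \cite{Br}. When $r$ exceeds this exponent, commutators are negligible and the identity passes to differential operators.

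Besides \cite{Te}, the closest earlier result that we know is due to N.~Honda \cite{Ho1,Ho2}. Extending the work of M.~Kashiwara and T.~Kawai \cite{KK}, he shows that the irregularity at the generic points of the characteristic variety controls the Gevrey growth of the holomorphic microfunction solutions along every submanifold. This may give another approach to boundedness along hypersurfaces. We do not use it. As far as we know, it treats neither nearby cycles nor Laurent's varieties in higher codimension.

For theorem \ref{T2}, we study how Laurent's varieties change when the index varies and when the module is twisted by an exponential (see section \ref{twist}). We then choose the equation of $Z$ so that it isolates a given point of the variety, in the manner of a test function for the microsupport of a sheaf. A Newton--Puiseux process produces the required connection $\N$ (see section \ref{hyp}). Theorem \ref{T3} comes from a change of variables (see section \ref{high}).

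\section{Three notions of slope}\label{defs}

\subsection{Algebraic slopes}
Let $Y$ be a submanifold of $X$ of codimension $p$. We use coordinates $(x,t)$, $t\in\C^p$, with $Y=\{t=0\}$, and we denote by $(\xi,\tau)$ the symbols of $(\partial_x,\partial_t)$. Let $F$ be the order filtration of $\D_X$. Let $V$ be the filtration along $Y$, for which $x$, $\partial_x$, $t$, $\partial_t$ have weights $0$, $0$, $-1$, $1$. For $r\ge0$ rational, set
$$L^r_k=\sum_{ri+j\le k}F_i\cap V_j .$$
Thus $x$, $\partial_x$, $t$, $\partial_t$ have weights $0$, $r$, $-1$, $r+1$, and
\begin{equation}\label{comm}
[L^r_k,L^r_l]\subset L^r_{k+l-r}.
\end{equation}
For $r>0$, the graded ring is $\OO_Y[\xi,t,\tau]$. The support of the graded module of $\M$ for a good $L^r$-filtration does not depend on this filtration. We denote it by $\Sigma^r_Y(\M)$. It is homogeneous for the above weights.

\begin{defi}
A rational number $r>0$ is an algebraic slope of $\M$ along $Y$ if $\Sigma^r_Y(\M)$ is not stable under the action $(t,\tau)\mapsto(\lambda t,\lambda^{-1}\tau)$ of $\C^*$.
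\end{defi}

\begin{theo}[\cite{La}, see also \cite{LM}]\label{lagr}
If $\M$ is holonomic, $\Sigma^r_Y(\M)$ is Lagrangian for the form $d\xi\wedge dx+d\tau\wedge dt$. In particular, it is empty or of pure dimension $n$.
\end{theo}

\begin{lemm}\label{theta}
Let $\theta=\sum t_i\tau_i$.
\begin{enumerate}
\item $r$ is an algebraic slope if and only if $\theta$ is not identically zero on $\Sigma^r_Y(\M)$.
\item If $p=1$ and $a\in Y$, then $\theta$ takes finitely many values on $\Sigma^r_Y(\M)\cap\{x=a,\ t=1\}$.
\end{enumerate}
\end{lemm}

\begin{proof}
The action of $\C^*$ is the Hamiltonian flow of $\theta$. It preserves a Lagrangian variety if and only if $\theta$ is constant on each component. As $\theta$ has weight $r>0$, such a constant is zero. This gives (1).

For (2), on $t\ne0$ the symplectic form is $d\xi\wedge dx+d\theta\wedge dt/t$. Its contraction with the vector field $r\xi\partial_\xi+r\theta\partial_\theta-t\partial_t$ is $r\xi\,dx+r\theta\,dt/t+d\theta$. This form vanishes on $\Sigma^r_Y(\M)$, hence on the smooth locus of each of its subvarieties. So $d\theta=0$ on the algebraic set considered in (2).
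\end{proof}

\subsection{Analytic slopes}\label{graph}
Assume that $p=1$. A series $\sum c_k(x)t^k$ is Gevrey of order $s$ if $\sum c_k(x)t^k/(k!)^{s-1}$ converges. Let $\mathcal Q(s)$ be the sheaf of such series modulo the convergent ones.

\begin{theo}[\cite{Me}, \cite{LM}]\label{LMth}
The complexes $R\mathcal Hom_{\D_X}(\M,\mathcal Q(s))$ form a locally finite increasing filtration of the perverse sheaf $\Irr_Y(\M)$. It jumps at $s=1+1/r$ if and only if $r$ is an algebraic slope of $\M$ along $Y$.
\end{theo}

From now on we simply speak of slopes. Let $f:X\to\C^p$ be holomorphic and let $i_f:X\to X\times\C^p$ be its graph. We set
$$\Sigma^r(\M,f)=\Sigma^r_{X\times\{0\}}(i_{f+}\M).$$
The slopes of $\M$ along $f$ are those of $i_{f+}\M$ along $X\times\{0\}$. For $p=1$, this defines the slopes along the divisor of $f$. They depend only on the divisor. Indeed, if $u$ is a unit, the change of variable $t\mapsto ut$ maps $\Sigma^r(\M,f)$ onto $\Sigma^r(\M,uf)$ by
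\begin{equation}\label{unit}
(x,\xi,t,\theta)\longmapsto\Big(x,\ \xi-\theta\,\frac{du}{u},\ ut,\ \theta\Big).
\end{equation}

If $f$ is a submersion, the slopes along $f$ are the slopes along $f^{-1}(0)$. Indeed, take coordinates $(x,f)$ on $X$. In the coordinates $(x,t,f-t)$, the module $i_{f+}\M$ is the external product of $\M$ and of the Dirac module in the variables $f-t$.

We shall use the stalk of $i_{f+}\M$ at $(a,0)$, where $f(a)=0$. Write $\OO$, $D$, $M$ for the stalks of $\OO_X$, $\D_X$, $\M$ at $a$. This stalk is $M_f=M[\tau_1,\dots,\tau_p]$, where $\partial_{t_i}$, $t_i$, $\partial_{x_j}$ act respectively by
\begin{equation}\label{action}
\tau_i,\qquad f_i-\frac{\partial}{\partial\tau_i},\qquad
\partial_{x_j}-\sum_i\frac{\partial f_i}{\partial x_j}\,\tau_i .
\end{equation}
Each element of $M_f$ is killed by powers of the $t_i-f_i$, so a holomorphic function acts on it as a polynomial in $t$ does. Therefore good filtrations can be computed over the ring $D[t]\langle\partial_t\rangle$.

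\subsection{Nearby slopes}
Assume that $p=1$. We denote by $\psi_f$ the nearby cycle functor of Kashiwara and Malgrange, with all eigenvalues of the monodromy. Let $w=t^{1/\nu}$ and $q\in w^{-1}\C[w^{-1}]$. The \emph{order} of $q$ is its degree in $t^{-1}$. We denote by $\N_q$ the connection $\C[w^{\pm1}]e^q$ in the variable $t$.

The module $\psi_f(\M\otimes f^+\N)$ depends only on the formal type of $\N$ (see \cite{Te}). By the Levelt--Turrittin decomposition, Teyssier's definition of the positive nearby slopes takes the following form.

\begin{defi}
A rational number $r>0$ is a nearby slope of $\M$ for $f$ if $\psi_f(\M\otimes f^+\N_q)\ne0$ for some $q$ of order $r$.
\end{defi}

\begin{rema}\label{psi}
The stalk $\psi_f(\M)_a$ is zero if and only if $M_f[t^{-1}]$ is finitely generated over $D[t]\langle t\partial_t\rangle$. Indeed, the step $U=V_{<0}M_f$ of the Kashiwara--Malgrange filtration is finitely generated over this ring, $M_f[t^{-1}]$ is the union of the $t^{-k}U$, and $\psi_f(\M)_a$ is the graded module of a finite filtration of $U/tU$.
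\end{rema}

\section{A bound in terms of the multiplicity}\label{bound}

\subsection{Notations}
We fix $Y=\{t=0\}$ and $a\in Y$. We may assume that $M=\M_a$ is not zero. We set $\mu=\mu_a(\M)$ and $K=2n\mu$.

For $\ep\in\C$, let $\iota_\ep(x,\xi,t,\tau)=(x,\ep t;\ep\xi,\tau)\in T^*X$. The normal cone $C_Y(\M)$ of $\Ch(\M)$ along $T^*_YX$ is the fibre at $\ep=0$ of the closure of
$$\{(Q,\ep)\ |\ \ep\ne0,\ \iota_\ep(Q)\in\Ch(\M)\}.$$
It is an analytic set of dimension at most $n$. It is stable under the dilations of $(t,\xi)$ and under those of $(\xi,\tau)$.

A holonomic module is pure. By \cite[Theorem A:IV.4.11]{Bj}, $M$ therefore has a good $F$-filtration such that all the associated primes of $\gr^FM$ have codimension $n$. We fix such a filtration, and homogeneous generators $g_1,\dots,g_k$ of the annihilator of $\gr^FM$. We denote by $G_i$ the Taylor polynomial of order $K$ in $\ep$ of $g_i\circ\iota_\ep$. It belongs to the ring $R=\OO_{Y,a}[\xi,t,\tau,\ep]$.

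\subsection{Comparison with the normal cone}

\begin{theo}\label{cone}
If $r>K$, every point of $\Sigma^r_Y(\M)$ above $a$ belongs to $C_Y(\M)$.
\end{theo}

The commutative part of the proof consists of two lemmas. The first one is proved by a classical argument with Chow forms (compare \cite{JKS}).

\begin{lemm}\label{L1}
There is a constant $C$ such that, for $z\in T^*X$ near $(a,0)$,
$$\dist(z,\Ch(\M))^\mu\le C\max_i|g_i(z)|.$$
\end{lemm}

\begin{lemm}\label{L2}
Let $P=(a,\xi_0,t_0,\tau_0)\notin C_Y(\M)$, with $\tau_0$ small enough. There exists $b\in\OO_{Y,a}[\xi,t,\tau]$ such that $b(P)\ne0$ and
$$\ep^Kb\in(G_1,\dots,G_k,\ep^{K+1})R .$$
\end{lemm}

\begin{proof}[Proof of lemma \ref{L1}]
Let $\mathcal G$ be the extension of $\gr^FM$ to the analytic local ring of $T^*X$ at $(a,0)$. Its annihilator is generated by the $g_i$, and all its associated primes have dimension $n$. For a generic linear projection $\pi:\C^{2n}\to\C^n$, it is thus a finite torsion-free $\OO_{\C^n,0}$-module of rank $\mu$.

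Let $\ell$ be a linear form on $\C^{2n}$. The characteristic polynomial of $\ell$ acting on $\mathcal G$ has coefficients in the normal ring $\OO_{\C^n,0}$. Substituting $\ell$ in it gives a germ $\chi_\ell$. As $\mathcal G$ is torsion-free, $\chi_\ell$ kills $\mathcal G$ by the Cayley--Hamilton theorem. For $\pi(z)$ generic,
$$\chi_\ell(z)=\prod_{j=1}^\mu\ell(z-z_j),$$
where $z_1,\dots,z_\mu$ are the points of the characteristic cycle above $\pi(z)$, repeated according to their multiplicities.

The coefficients of $\chi_\ell$, seen as a polynomial in $\ell$, belong to $(g_1,\dots,g_k)$. The norm of a product of $\mu$ linear polynomials is at least a positive constant times the product of their norms. Hence $\prod_j\|z-z_j\|\le C\max|g_i(z)|$. This gives the inequality on a dense set, and it extends by continuity.
\end{proof}

\begin{proof}[Proof of lemma \ref{L2}]
\leavevmode
\begin{itemize}
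\item[$\bullet$] The analytic local ring of $T^*X$ at $(a,0)$ has dimension $2n$. So the ideal $(g_1,\dots,g_k)$ has a reduction with $2n$ generators $h_1,\dots,h_{2n}$ (see \cite[ch.~8]{HS}). The $h_j$ belong to this ideal and $\max|g_i|\le C'\max|h_j|$ near $(a,0)$. We take $\tau_0$ so small that these properties and lemma \ref{L1} hold near $\iota_0(P)$.

\item[$\bullet$] As $P\notin C_Y(\M)$, there is $\eta\in\,]0,1[$ such that the image under $\iota_\ep$ of the ball $B(P,2\eta)$ does not meet $\Ch(\M)$ for $0<|\ep|<\eta$. If $Q\in B(P,\eta)$, this image contains the ball of radius $\eta|\ep|$ centered at $\iota_\ep(Q)$. So $\dist(\iota_\ep(Q),\Ch(\M))\ge\eta|\ep|$. Setting $H_j(Q,\ep)=h_j(\iota_\ep(Q))$, we obtain near $(P,0)$
$$|\ep|^\mu\le C''\max_j|H_j| .$$

\item[$\bullet$] Let $J=(H_1,\dots,H_{2n})$ in the analytic local ring at $(P,0)$. By this inequality, $\ep^{K}$ is integral over $J^{2n}$. The Brian\c con--Skoda theorem (\cite{BS}, \cite[ch.~13]{HS}) states that, for an ideal $J$ with $l$ generators in a regular local ring, the integral closure of $J^l$ is contained in $J$. Hence $\ep^K\in J\subset(G_1,\dots,G_k,\ep^{K+1})$.

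This local ring is faithfully flat over the localization of $R$ at $(P,0)$. So $\ep^Kb\in(G_1,\dots,G_k,\ep^{K+1})R$ for some $b\in R$ with $b(P,0)\neq0$. We can replace $b$ by its value at $\ep=0$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of theorem \ref{cone}]
Let $P\notin C_Y(\M)$ be a point above $a$. Both $\Sigma_Y^r(\M)$ and $C_Y(\M)$ are homogeneous for the weights of $L^r$. So we may assume that $\tau_0$ is small, and take $b$ as in lemma \ref{L2}. Choose an integer $\nu\ge1$ with $\nu r\in\Z$ and set $\kappa=K+1/\nu$. Then $\kappa\le\min(r,K+1)$.
\begin{itemize}
\item[$\bullet$] Consider the Rees ring $\mathcal R=\bigoplus_{j\in\frac1\nu\Z}L^r_j\,\ep^j$ at $a$. By \eqref{comm}, $\mathcal R/\ep^\kappa\mathcal R$ is commutative. It becomes an $R$-algebra through
$$t\mapsto\ep^{-1}t,\qquad\xi\mapsto\ep^r\partial_x,\qquad\tau\mapsto\ep^{r+1}\partial_t .$$
Put $\hbar=\ep^{r+1}$. We have $\hbar^jF_j\subset\mathcal R$ for all $j$. Let $P_i$ be an operator of order $d_i$ with principal symbol $g_i$. The terms of $\hbar^{d_i}P_i$ of order less than $d_i$ lie in $\hbar\mathcal R$. The Taylor remainders of order $K+1$ in $t$ of the coefficients lie in $\ep^{K+1}\mathcal R$. Thus the image of $G_i$ in $\mathcal R/\ep^\kappa\mathcal R$ is the class of $\hbar^{d_i}P_i$.

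\item[$\bullet$] Choose $m_j\in F_{k_j}M$ whose classes generate $\gr^FM$, and set
$$E=\sum_j\mathcal R\,\hbar^{k_j}m_j\subset M[\ep^{\pm1/\nu}].$$
This is the Rees module of a good $L^r$-filtration, whose graded module is $E/\ep^{1/\nu}E$. As $g_i$ kills $\gr^FM$, we have $P_im_j\in\sum_lF_{d_i+k_j-k_l-1}\,m_l$. So $\hbar^{d_i}P_i\cdot\hbar^{k_j}m_j\in\hbar E$. By commutativity, $G_i$ kills the whole of $E/\ep^\kappa E$.

\item[$\bullet$] Let $\tilde b\in\mathcal R$ lift the image of $b$. Lemma \ref{L2} gives $\ep^K\tilde bE\subset\ep^\kappa E$. Since $E$ has no $\ep$-torsion, $\tilde bE\subset\ep^{1/\nu}E$. So $b$ kills the graded module, and $P\notin\Sigma^r_Y(\M)$.\qedhere
\end{itemize}
\end{proof}

\subsection{Proof of theorem \ref{T1}}
Let $r>2n\mu$. By theorem \ref{cone}, $\Sigma^r_Y(\M)\subset C_Y(\M)$. By theorem \ref{lagr}, $\Sigma^r_Y(\M)$ is then a union of irreducible components of $C_Y(\M)$. These components are stable under $(t,\tau)\mapsto(\lambda t,\lambda^{-1}\tau)$, so $r$ is not a slope. This proves (1).

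For (2), we apply (1) to $i_{f+}\M$ on $X\times\C$. In the coordinates $(x,t-f)$, its characteristic cycle is the product of that of $\M$ and of a line. So its multiplicities are at most $\mu$.\qed

\medskip
Theorem \ref{LMth} now gives a uniform convergence statement.

\begin{coro}
Under the hypothesis of theorem \ref{T1}, a formal solution of $\M$ along any smooth hypersurface converges if it is Gevrey of order $s<1+\frac1{2n\mu}$.
\end{coro}

\section{Variation of the index and exponential twists}\label{twist}

\subsection{Definitions}
Let $f$ be a function with $f(a)=0$, and let $x$ be coordinates on $X$ centered at $a$. We also write $\theta$ for the operator $t\partial_t$. With $w=t^{1/\nu}$, we set
$$B=D[w^{\pm1}]\langle\theta\rangle,\qquad S=\OO[w^{\pm1},\xi,\theta].$$
A term $c(x)w^l\partial_x^\alpha\theta^j$ has \emph{type} $(|\alpha|+j,-l/\nu)$. The $L^\rho$-weight of a type $(i,v)$ is $\rho i+v$. For $\rho>0$, the graded ring of $B$ is $S$.

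We fix a finite system of $k$ generators of $M_f$. For $q\in w^{-1}\C[w^{-1}]$, it gives a presentation
$$M_f\otimes_{\C[t]}\C[w^{\pm1}]e^q=B^k/I_q .$$
By the projection formula, this module is the stalk of $i_{f+}(\M\otimes f^+\N_q)$. The submodule $I_q$ is the image of $I_0$ under the automorphism $\theta\mapsto\theta-tq'(t)$ of $B$. We denote by $\gr^\rho I_q$ the module generated by its $L^\rho$-symbols. For $\rho>0$ rational, we set
$$Z^\rho(q)=S^k\big/\big(\gr^\rho I_q+(w-1)S^k\big).$$
This is an $\OO[\xi,\theta]$-module. It does not change when $\nu$ is replaced by a multiple. We have the following properties.
\begin{enumerate}
\item[(a)] The support of $Z^\rho(0)$ is $\Sigma^\rho(\M,f)\cap\{t=1\}$. The support of $Z^\rho(q)$ is contained in $\Sigma^\rho(\M\otimes f^+\N_q,f)\cap\{t=1\}$. Indeed, inverting $t$ commutes with taking graded modules, and $\C[w^{\pm1}]$ is finite over $\C[t^{\pm1}]$.
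\item[(b)] Adding to $q$ a term $\frac c\rho t^{-\rho}$, and terms of smaller order, translates $Z^\rho(q)$ by $\theta\mapsto\theta-c$.
\item[(c)] $Z^\rho(q)$ is invariant under the multiplication of $(\xi,\theta)$ by $e^{2i\pi\nu\rho}$. Indeed, the degrees $d$ in $(\xi,\theta)$ which occur in an $L^\rho$-homogeneous element have the same value of $\nu\rho d$ modulo $\Z$.
\end{enumerate}

If $Z$ is a quotient of $\OO[\xi,\theta]^k$, we denote by $Z_+$ its graded module for the filtration by the degree in $(\xi,\theta)$. We denote by $Z_-$ its graded module for the $(\xi,\theta)$-adic filtration. Finally, $o$ is the point $x=0$, $\xi=0$, $\theta=0$.

\begin{lemm}\label{vanish}
\leavevmode
\begin{enumerate}
\item $\psi_f(\M\otimes f^+\N_q)_a=0$ if and only if $\gr^0I_q=\gr^0B^k$.
\item This holds if $o$ is not in the support of $Z^\rho(q)$ for some $\rho>0$.
\end{enumerate}
\end{lemm}

\begin{proof}
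Let $U$ be the image of $(L^0_0B)^k$ in $B^k/I_q$. The equality in (1) means that $U=wU$. This is equivalent to the finite generation of $B^k/I_q$ over $L_0^0B=D[w]\langle\theta\rangle$, or over $D[t]\langle\theta\rangle$. So (1) follows from remark \ref{psi}.

Under the hypothesis of (2), $S^k/\gr^\rho I_q$ is killed by a homogeneous element which is not zero at $o$, $w=1$. After multiplication by a unit, this element has weight $0$ and is congruent to $1$ modulo $(\xi,\theta)$. Hence, for each basis vector $e_j$, $I_q$ contains an element $e_j+R_j$ in which each type $(i,v)$ of $R_j$ satisfies either $\rho i+v<0$, or $\rho i+v=0$ and $i>0$. In both cases $v<0$. So $e_j\in\gr^0I_q$.
\end{proof}

\subsection{Variation of the index}
We fix $q$ and write $I=I_q$. A rational number $\rho>0$ is \emph{critical} for $q$ if $\gr^\rho I$ is not homogeneous in $(\xi,\theta)$. The next lemma is a version of the standard fan theorem of \cite{ACG}. We prove it for the ring $B$.

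\begin{lemm}\label{fan}
A bounded interval contains finitely many critical values. Let $0\le\rho_1<\rho<\rho_2$ be rational numbers, with no critical value in $]\rho_1,\rho_2[$. Then $Z^\rho(q)=Z^{\rho_2}(q)_-$. If $\rho_1>0$, then $Z^\rho(q)=Z^{\rho_1}(q)_+$. If $\rho_1=0$ and $Z^\rho(q)\neq0$, then $\gr^0I\ne\gr^0B^k$.
\end{lemm}

\begin{proof}
Fix a real number $\rho_0\ge0$ and a sign $\pm$, which is $+$ if $\rho_0=0$. Order the types $(i,v)$ lexicographically by $(\rho_0i+v,\pm i)$. Let $\omega(P)$ be the largest type in $P\in B^k$, and let $\ini(P)\in S^k$ be the sum of the terms of this type. Commutators lower $i$ and preserve $v$, so $\ini$ is multiplicative. We claim that $\gr^\rho I=\ini(I)$ for $\rho$ rational with $\pm(\rho-\rho_0)>0$ small enough.
\begin{itemize}
\item[$\bullet$] \emph{Division.} The module $\bigoplus_j\ini(I\cap F_j)h^j$ is finitely generated over the Noetherian ring $\OO[w^{\pm1},h,h\xi,h\theta]$. Choose finitely many $P_l\in I$ which generate $I$ and whose initial forms give generators of this module. Then every $P\in I$ can be written
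\begin{equation}\label{div}
P=\sum Q_lP_l,\qquad\omega(Q_lP_l)\le\omega(P).
\end{equation}
Indeed, if $P\in F_j$, we can cancel initial forms one after the other while staying in $F_j$. For any $N$, after finitely many steps the remainder lies in $w^N(I\cap F_j\cap L^0_0)$. The $\OO[w]$-module $I\cap F_j\cap L^0_0$ has finitely many generators, and each is a combination of the $P_l$. For $N$ large, this expresses the remainder as required.

\item[$\bullet$] \emph{Relations.} Take finitely many generators of the relations between the $\ini(P_l)$, each homogeneous for the grading by types. By \eqref{div}, each is the leading part of a relation $\sum R_lP_l=0$. Only finitely many types occur in the $P_l$ and in these relations. So, for $\rho$ as in the claim, their leading parts for $L^\rho$ and for $\omega$ are the same.

Let $P=\sum Q_lP_l\neq0$. If some $Q_lP_l$ has a larger $L^\rho$-order than $P$, the terms of top order give a relation between the $\ini(P_l)$. Subtracting multiples of the lifted relations lowers this top order. The orders lie in a discrete set, so the process stops. Hence the $\ini(P_l)$ generate $\gr^\rho I$, which proves the claim.

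\item[$\bullet$] \emph{Conclusion.} By the claim, the critical values accumulate at no real number $\rho_0\geq0$. If $\rho_0>0$ is irrational or not critical, both signs give the same module, so $\gr^\rho I$ is constant near $\rho_0$. It is therefore constant on $]\rho_1,\rho_2[$. There it is generated by the terms of highest degree in $(\xi,\theta)$ of the elements of $\gr^{\rho_1}I$, and also by the terms of lowest degree of the elements of $\gr^{\rho_2}I$. For a positive index these operations commute with setting $w=1$, by the observation made in (c).\qedhere
\end{itemize}
\end{proof}

\section{When the codimension is one}\label{hyp}

\subsection{Laurent's varieties in terms of nearby cycles}
We keep the notations of section \ref{twist}. We describe the points of $\Sigma^r(\M,f)$ where $\theta\ne0$, in the coordinates $(x,\xi,t,\theta)$. By homogeneity, it is enough to consider those with $t=1$.

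\begin{theo}\label{test}
Let $\theta_0\ne0$. The point $P=(a,\xi_0,1,\theta_0)$ belongs to $\Sigma^r(\M,f)$ if and only if there exist a unit $u\in\OO$ with $u(a)=1$ and $du(a)=\xi_0/\theta_0$, and
$$q=\frac{\theta_0}{r}\,t^{-r}+\text{terms of smaller order},$$
such that $\psi_{uf}(\M\otimes(uf)^+\N_q)_a\ne0$.
\end{theo}

The existence of $u$ and the existence of $q$ are the subject of two lemmas.

\begin{lemm}\label{L3}
If $P\in\Sigma^r(\M,f)$, there is a unit $u$ with $u(a)=1$ and $du(a)=\xi_0/\theta_0$, such that $a$ is an isolated point of $\{x\ |\ (x,0,1,\theta_0)\in\Sigma^r(\M,uf)\}$.
\end{lemm}

\begin{lemm}\label{L4}
Assume that the support of $Z^r(q_0)$ has dimension $n$ at $o$ and meets $\{\xi=0,\ \theta=0\}$ only at $o$. Then there exists $q$ such that $q-q_0$ has order less than $r$ and $\psi_f(\M\otimes f^+\N_q)_a\ne0$.
\end{lemm}

\begin{proof}[Proof of lemma \ref{L3}]
Let $\Lambda$ be a small neighbourhood of $P$ in $\Sigma^r(\M,f)\cap\{t=1\}$. By theorem \ref{lagr} and by homogeneity, it has pure dimension $n$. For a symmetric matrix $A$, set
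$$u=\exp\Big(\frac{\xi_0\cdot x}{\theta_0}+\frac12\,x\cdot Ax\Big),\qquad
\Lambda_A=\Lambda\cap\Big\{\frac\xi\theta-\frac{\xi_0}{\theta_0}=Ax\Big\}.$$
A point of $\Lambda$ with $x\ne0$ imposes $n$ independent affine conditions on $A$. By a dimension count, $\Lambda_A\cap\{x\ne0\}$ is discrete for almost all $A$. For such an $A$, the analytic set $\Lambda_A$ is contained in $\{x=0\}$ near $P$.

By \eqref{unit}, $(x,0,1,\theta_0)\in\Sigma^r(\M,uf)$ means that $(x,\theta_0\,du/u,1/u,\theta_0)\in\Sigma^r(\M,f)$. This holds for $x=0$. If it holds for a small $x$, we bring $t$ back to $1$ by homogeneity, which does not change $x$ or $\xi/\theta$. We obtain a point of $\Lambda_A$ near $P$. So $x=0$.
\end{proof}

\begin{proof}[Proof of lemma \ref{L4}]
We say that a quotient $Z$ of $\OO[\xi,\theta]^k$ is \emph{punctual of degree $m$} if the image of the polynomials of degree at most $j$ has finite length $mj^n/n!+O(j^{n-1})$, with $m>0$. Such a module is supported above $a$, and $m$ is an integer. A module $Z$ is punctual of degree $m$ if and only if $Z_+$ is.
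\begin{itemize}
\item[$\bullet$] Assume that $Z^\rho(q)$ is punctual of degree $m$. By (a) and lemma \ref{theta}, its support lies in finitely many planes $\{x=0,\ \theta=c\}$. Let $m_c\ge0$ be its multiplicities along these planes. Then $m=\sum m_c$. Let $m_c>0$ and $\tilde q=q+\frac c\rho t^{-\rho}$. By (b) and the additivity of the Hilbert--Samuel multiplicity, $Z^\rho(\tilde q)_-$ is punctual of degree $m_c$.

\item[$\bullet$] We say that $(q,\rho)$ is \emph{admissible of degree $m$} if $0<\rho\le r$, if $q-q_0$ has order less than $r$, and if $Z^\rho(q)_-$ is punctual of degree $m$. The pair $(q_0,r)$ is admissible. Indeed, by hypothesis $(\xi,\theta)$ is an ideal of definition for $Z^r(q_0)$ at $o$, and the Hilbert--Samuel polynomial has degree $n$.

We choose an admissible pair $(q,\rho)$ whose degree $m$ is as small as possible. We fix $\nu$ such that $q\in\C[t^{-1/\nu}]$.

\item[$\bullet$] Assume that $q$ has a critical value less than $\rho$, and let $\rho'$ be the largest one. By lemma \ref{fan}, $Z^{\rho'}(q)_+=Z^\rho(q)_-$. So $Z^{\rho'}(q)$ is punctual of degree $m$. For each $c$ with $m_c>0$, the pair $(q+\frac c{\rho'}t^{-\rho'},\rho')$ is admissible of degree $m_c$. As $m$ is minimal, there is only one such $c$, and $m_c=m$. By (c), either $c=0$ or $\nu\rho'\in\Z$. Thus we obtain a new admissible pair with the same $m$, the same $\nu$ and a smaller index.

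\item[$\bullet$] We repeat this step. The polynomial $q$ changes only at indices in $\frac1\nu\Z\,\cap\,]0,r]$, and each $q$ has finitely many critical values in $]0,r]$. So we reach an admissible pair $(q,\rho)$ with no critical value less than $\rho$. By lemma \ref{fan}, $\gr^0I_q\neq\gr^0B^k$. We conclude by lemma \ref{vanish}.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of theorem \ref{test}]
We apply section \ref{twist} to the function $uf$. Assume that $u$ and $q$ exist. By lemma \ref{vanish}, $o$ is in the support of $Z^r(q)$. By (a) and (b), $(a,0,1,\theta_0)\in\Sigma^r(\M,uf)$. By \eqref{unit}, $P\in\Sigma^r(\M,f)$.

Conversely, let $P\in\Sigma^r(\M,f)$. Take $u$ as in lemma \ref{L3} and $q_0=\frac{\theta_0}rt^{-r}$. By (a), (b) and theorem \ref{lagr}, the hypotheses of lemma \ref{L4} hold for $uf$. This lemma gives $q$.
\end{proof}

\subsection{Proof of theorem \ref{T2} and consequences}
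If $r$ is a slope along $Z$, lemma \ref{theta} gives, for a local equation $f$, a point of $\Sigma^r(\M,f)$ with $\theta\ne0$. We may assume that $t=1$. By theorem \ref{test}, $r$ is a nearby slope for an equation $uf$. Conversely, if $r$ is a nearby slope for a local equation $f$, theorem \ref{test} with $u=1$ gives a point of $\Sigma^r(\M,f)$ with $\theta\neq0$.\qed

\begin{rema}
It is necessary to vary the equation. Let $\M=\OO_{\C^2}[1/x_2]e^{x_1/x_2}$ and $f=x_2$. Then $1$ is a slope along $\{x_2=0\}$. But $t\xi_1=1$ on $\Sigma^1(\M,f)$, so this variety does not meet $\{\xi=0\}$. By theorem \ref{test}, $1$ is not a nearby slope for $f$.
\end{rema}

\begin{coro}
\leavevmode
\begin{enumerate}
\item If $\mu_a(\M)\le\mu$ for all $a$, the nearby slopes of $\M$ for all germs of functions are at most $(2n+2)\mu$.
\item $\M$ is regular if and only if it has no positive nearby slope for any germ of function.
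\end{enumerate}
\end{coro}

\begin{proof}
(1) follows from theorems \ref{T1} and \ref{T2}. The module $\M$ is regular if and only if its irregularity complex along every germ of hypersurface is zero \cite{Me}. By theorem \ref{LMth}, applied to the graph of an equation, this means that there is no slope along any germ of divisor. So (2) follows from theorem \ref{T2}.
\end{proof}

The regularity criterion of \cite[Theorem 4]{Te} involves the nearby slopes of all the inverse images of $\M$ by quasi-finite maps. By (2), those of $\M$ suffice.

\section{When the codimension is arbitrary}\label{high}

Let $f=(f_1,\dots,f_p):X\to\C^p$ be holomorphic. We pass to the single function $\sum y_if_i$, as is done for Bernstein--Sato polynomials in \cite{Mu}. By subsection \ref{graph}, theorem \ref{T3} is the case of the next proposition in which $f$ is a submersion.

\begin{prop}
The slopes of $\M$ along $f$ are the slopes of $\M\boxtimes\OO_{\mathbb P^{p-1}}$ along the divisor of $\sum y_if_i$.
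\end{prop}

\begin{proof}
Consider the chart $y_1=1$, and set $y=(y_2,\dots,y_p)$ and $g=\sum y_if_i$. Let $T$ be the graph variable of $g$ and let $\sigma=\partial_T$. Fix $a\in f^{-1}(0)$.
\begin{itemize}
\item[$\bullet$] The substitution $\tau_i=\sigma y_i$ identifies $M[\tau][\tau_1^{-1}]$ with $M[y][\sigma^{\pm1}]$. We have $\frac\partial{\partial\sigma}=\sum y_i\frac\partial{\partial\tau_i}$ and $\frac\partial{\partial y_i}=\sigma\frac\partial{\partial\tau_i}$. Comparing the formulas \eqref{action} for $f$ and for $g$, we see that the actions of $D$ agree and that
$$\sigma=\tau_1,\qquad y_i=\tau_i\tau_1^{-1},\qquad T=\sum y_it_i,\qquad\partial_{y_i}=-\tau_1t_i .$$
These formulas define an isomorphism between the rings $D[t]\langle\tau\rangle[\tau_1^{-1}]$ and $D[y,T]\langle\partial_y,\sigma\rangle[\sigma^{-1}]$. The elements above have weights $r+1$, $0$, $-1$, $r$ on both sides, so the isomorphism and its inverse preserve $L^r$. On symbols, $T\sigma=\sum t_i\tau_i$.

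\item[$\bullet$] Taking graded modules commutes with these localizations, and with the flat extension from $\OO[y]$ to the holomorphic functions of $(x,y)$. So, above $a$, the sets $\Sigma^r(\M,f)\cap\{\tau_1\ne0\}$ and $\Sigma^r(\M\boxtimes\OO,g)\cap\{\sigma\neq0\}$ are in a bijection which preserves $\theta$. The same holds in the other charts, and $\theta\ne0$ implies $\tau\ne0$ on one side and $\sigma\neq0$ on the other.

\item[$\bullet$] It remains to consider a point of $\{g=0\}$ at which $f\neq0$. There $f_i\ne0$ for some $i\ge2$. The operator $\partial_{y_i}+f_i\partial_T$ kills the generators coming from $\M$, and its $L^r$-symbol is $f_i\sigma$. So $\theta=T\sigma$ vanishes on $\Sigma^r(\M\boxtimes\OO,g)$ above this point.
\end{itemize}
We conclude by lemma \ref{theta}.
\end{proof}

\begin{rema}\label{example}
In codimension $2$, an algebraic slope along $Y$ need not give any jump of the complex of Gevrey solutions along $Y$. Let $Y=\{0\}\subset\C^2$, $\alpha\notin\Z$, $v=t_1^\alpha e^{1/(t_1t_2)}$ and $\M=\D v$.

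Filter $\C\{t_1,t_2\}[1/(t_1t_2)]v$ by giving $t_1^it_2^jv$ the weight $-i-j$. This filtration is compatible with $L^2$. Its graded module is $\C[t_1^{\pm1},t_2^{\pm1}]$, on which $t_1\tau_1=t_2\tau_2=-1/(t_1t_2)$. It is generated by the class of $v$, so it is a quotient of the graded module of $\M$ for the good filtration $L^2_\bullet v$. Hence $\theta$ is not zero on $\Sigma^2_Y(\M)$, and $2$ is a slope.

On the other hand, let $W$ be the Weyl algebra and $\delta=t_1\partial_{t_1}-t_2\partial_{t_2}$. The action of $\delta$ on $Wv$ is diagonalizable, with eigenvalues in $\alpha+\Z$. The same holds on $W/W(\delta-\beta)$ for $\beta\in\alpha+\Z$. So $Wv$ has a left resolution by finite sums of these modules. The operators $\delta-\beta$ are bijective on convergent series, on Gevrey series of every order, and on formal series. Hence the complex of solutions of $\M$ in each of these spaces is zero.
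\end{rema}

\end{document}
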